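\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dive}{\mathrm{div}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\re}{\mathrm{Re}}
\let\eps\varepsilon

\title{On the universal dynamics of two diffusing species with nonreciprocal nonlocal drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Two populations which diffuse and interact through even convolution kernels form a Wasserstein gradient flow when their two cross-interaction kernels coincide. We prove that an arbitrarily small difference between these kernels is enough to produce essentially any finite-dimensional dynamics, in every space dimension. With porous medium diffusion, every polynomial differential equation is realized \emph{exactly} on an exponentially attracting family of solutions. With linear diffusion, every $C^1$ vector field is realized up to an arbitrarily small $C^1$ error, for an open set of kernels. Strange attractors and Turing complete dynamics therefore occur arbitrarily close to gradient flows.
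\end{abstract}

\medskip

\textbf{MS Classification:} 35K40, 35B40, 35B42, 37L25, 35Q92.

\section{Introduction}

A standard model for two populations whose members avoid crowding and exert pairwise forces on each other is
\begin{equation}\label{sys}
\begin{cases}
\partial_t \rho_1=\nu_1\Delta\rho_1^{m_1}+\dive\big(\rho_1\nabla(F\star\rho_1+G\star\rho_2)\big),\\
\partial_t \rho_2=\nu_2\Delta\rho_2^{m_2}+\dive\big(\rho_2\nabla(H\star\rho_1+K\star\rho_2)\big).
\end{cases}
\end{equation}
Here $\rho_1,\rho_2$ are probability densities on the torus $\T^d=\R^d/\Z^d$, $\nu_i>0$ and $m_i\ge1$. The four kernels are smooth and even, and we call such kernels \emph{admissible}. The kernel $G$ describes how the first species reacts to the second, and $H$ how the second reacts to the first.

\smallskip

When $G=H$, action equals reaction and \eqref{sys} is a gradient flow for the Wasserstein metric in the sense of \cite{jko,otto,ags}. The free energy decreases, so every solution approaches the set of steady states. Finer descriptions of the long-time behavior are built on this fact, see \cite{cmv,chvy} for one species and \cite{bmz} for systems. In applications, however, $G$ and $H$ have no reason to agree, and then the gradient structure is lost in general. Di Francesco and Fagioli \cite{dff} proved well-posedness in this \emph{nonreciprocal} case without diffusion. Carlier and Laborde \cite{cl} proved it with diffusion, by viewing \eqref{sys} as a \emph{regular perturbation} of a gradient flow (see also \cite{cl2,def}). Their results show that, on bounded time intervals, such perturbations behave like gradient flows: solutions exist, are unique, and depend on the data in a Lipschitz way, with a constant $e^{Ct}$.

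\smallskip

This leaves the following question open: what remains of the gradient flow picture as $t\to\infty$? Nonreciprocal forces are known to sustain time-dependent states \cite{fhlv}, and simulations of models like \eqref{sys} show oscillating and irregular patterns \cite{pl}. Time-periodic solutions have been constructed for other mean-field equations \cite{sch,lp}. One could still hope that \eqref{sys} has a limited repertoire of behaviors, at least if $G-H$ is small. Its nonlocal term is only quadratic, it commutes with translations and reflections, and there are only two species. We are not aware of an earlier proof that \eqref{sys} has even one chaotic solution.

\smallskip

We show that there is no such limitation, even for $d=1$. For porous medium diffusion, given a polynomial vector field $f$ on $\R^n$, we construct kernels with $F=K=0$ and $G-H$ arbitrarily small for which \eqref{sys} contains the equation $\dot z=f(z)$ exactly, up to the unit of time. The corresponding solutions attract their neighbors exponentially fast, modulo translations. For linear diffusion, we realize any $C^1$ vector field up to a small $C^1$ error on an attracting invariant manifold, and this persists under small changes of the kernels. The number $n$ is arbitrary and unrelated to $d$. The setting is minimal, since one species with an even kernel, or two species with $G=H$, always form a gradient flow.

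\smallskip

The idea of realizing prescribed vector fields inside parabolic equations is due to Pol\'a\v cik and his coauthors \cite{fp,pol,dp}, and was developed by Vakulenko \cite{vak1,vak2}. In these works one is free to choose the local nonlinearity, or coefficients depending on $x$. Neither is available in \eqref{sys}. Exact embeddings and Turing completeness have been studied for Hamiltonian and fluid equations, see Tao \cite{tao} and Cardona, Miranda and Peralta-Salas \cite{cmp}. We borrow three ideas from the literature: a concentrated profile whose center follows an ODE \cite{lp}, the representation of polynomials by ridge functions \cite{pinkus}, and the approximation of flows by networks with fast hidden units \cite{fn,vak1}. What is new is the way these are produced by even convolution kernels.

\smallskip

In section \ref{sec-pme} we state the exact realization theorem for porous medium diffusion, and in section \ref{sec-proof} we prove it. Section \ref{sec-lin} treats linear diffusion, by a different method. Section \ref{sec-cons} draws the consequences.

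\section{The porous medium case and exact realization}\label{sec-pme}

In this section and the next one, $m_1>1$ and $m_2>1$. By a solution of \eqref{sys} we mean a distributional solution which is continuous in time with values in $L^1$ and such that, on bounded time intervals, $\rho_i$ is bounded and $\nabla\rho_i^{m_i-1/2}$ is square integrable. For bounded initial data such a solution exists and is unique, by \cite[Theorems 4.1 and 6.1, Remark 6.2]{cl} and the maximum principle. Each $\rho_i$ solves a porous medium equation with a drift that is smooth in space. It therefore obeys the comparison principle and has finite speed of propagation, see \cite{bh} and \cite[Section 3]{ky}. We write $W_p$ for the $p$-Wasserstein distance, $1\le p\le\infty$.

\begin{thm}\label{thm-pme}
Let $d\ge1$, let $f$ be a polynomial vector field on $\R^n$ and let $\Omega\subset\R^n$ be open and bounded. There exist admissible kernels $W,G_1,H_1$, constants $\kappa,\eps_0,C>0$, and an embedding $z\mapsto\bar\rho[z]$ of $\Omega$ into the pairs of continuous probability densities, such that the following holds for \eqref{sys} with
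\begin{equation}\label{kernels}
F=K=0,\qquad G=W+\eps G_1,\qquad H=W+\eps H_1,\qquad 0<\eps\le\eps_0 .
\end{equation}
\begin{itemize}
\item[(i)] If $z(t)\in\Omega$ solves $\dot z=\eps f(z)$, then $\bar\rho[z(t)]$ solves \eqref{sys}.

\item[(ii)] Assume that $\Omega$ is forward invariant under $f$, and let $z_0\in\Omega$. There is $\eta_0>0$ with the following property. Let $\rho$ be a solution such that
\[
W_\infty(\rho_i(0),\bar\rho_i[z_0])\le\eta\le\eta_0,\qquad \rho_i(0)\le2\Vert\bar\rho_i[z_0]\Vert_{L^\infty},\qquad i=1,2.
\]
Then there are $x_\infty\in\R^d$ and a solution $z_\infty(t)\in\Omega$ of $\dot z=\eps f(z)$, with $|x_\infty|+|z_\infty(0)-z_0|\le C\eta$, such that for $i=1,2$ and all $t\ge0$
\begin{equation}\label{attr}
W_2\big(\rho_i(t),\bar\rho_i[z_\infty(t)](\cdot-x_\infty)\big)\le C\eta\, e^{-\kappa t/2}.
\end{equation}
\end{itemize}
\end{thm}

The proof is explicit. Each density $\bar\rho_i[z]$ is a sum of $N$ Barenblatt bumps whose positions are affine functions of $z$. We place the bumps so that different pairs are at different distances. Each pair then sees its own portion of the kernels, which we are free to prescribe. The reciprocal part $W$ acts as a system of springs which shapes the bumps and leaves $z$ free. The nonreciprocal part is a different polynomial for each pair. These polynomials are chosen so that their \emph{sum} is constant across each bump, which therefore moves without deformation at the required speed.

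\section{Proof of the exact realization theorem}\label{sec-proof}

We first build the kernels and prove (i). We then show that a solution made of separated bumps approaches the family $\bar\rho[z]$. Finally we show that the bumps do remain separated. Throughout, $\ee=(1,0,\dots,0)\in\R^d$, $i^*=3-i$ denotes the other species, and $B_r$ is the open ball of radius $r$ about the origin.

\subsection{Construction of the kernels}

Let $D\ge1$ be an integer with $\deg f\le D$, and set
\[
N=(D+1)^n,\qquad \ell=\frac1{8N^2},\qquad r=\frac\ell8 .
\]
Let $\xi_1,\dots,\xi_N$ be the points of the grid $\{0,\vartheta,\dots,D\vartheta\}^n$, where $\vartheta>0$ is so small that $|\xi_\alpha\cdot z|\le r/8$ for all $z\in\Omega$ and all $\alpha$. The next lemma is classical, see \cite{pinkus}.

\begin{lem}\label{lem-ridge}
There are polynomials $p_{\alpha\beta}$ of one variable such that
\begin{equation}\label{ridge}
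\sum_{\beta=1}^Np_{\alpha\beta}(s-\xi_\beta\cdot z)=-\xi_\alpha\cdot f(z),\qquad\forall (s,z)\in\R\times\R^n,\quad\alpha=1,\dots,N.
\end{equation}
\end{lem}

\begin{proof}
It is enough to show that, for each $j\le D$, the functions $(s-\xi_\beta\cdot z)^j$ span the homogeneous polynomials of degree $j$ in $(s,z)$. Let $\Lambda$ be a linear form which annihilates them. Then $\xi\mapsto\Lambda((s-\xi\cdot z)^j)$ is a polynomial of degree at most $D$ which vanishes on the grid, so it is zero. Its coefficients are nonzero multiples of the numbers $\Lambda(s^{j-|\gamma|}z^\gamma)$, $|\gamma|\le j$. Hence $\Lambda=0$.
\end{proof}

The bumps are placed near the points
\[
a_{1,\alpha}=\alpha\ell\,\ee,\qquad a_{2,\alpha}=-(N^2+N\alpha)\ell\,\ee,\qquad\alpha=1,\dots,N.
\]
The $2N^2$ points $\pm(a_{1,\alpha}-a_{2,\beta})$ are at mutual distance at least $\ell$ in $\T^d$. The closed balls of radius $2r$ about them are therefore disjoint. So an admissible kernel can be prescribed freely on the balls about the points $a_{1,\alpha}-a_{2,\beta}$, or on those about the points $a_{2,\alpha}-a_{1,\beta}$.

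Set $\nu_i'=\nu_iN^{1-m_i}$. For $\kappa>0$, let $\varphi_i$ be the probability density on $\R^d$ defined by
\begin{equation}\label{baren}
\frac{m_i\nu_i'}{m_i-1}\,\varphi_i(y)^{m_i-1}=\frac\kappa2\big(R_i^2-|y|^2\big)_+ ,
\end{equation}
where $R_i$ is determined by the mass. It satisfies $\nu_i'\nabla\varphi_i^{m_i}+\kappa y\varphi_i=0$. Since $R_i\to0$ as $\kappa\to\infty$, we can fix $\kappa$ so that
\begin{equation}\label{radius}
R_i^0:=R_i\sqrt{4+2^{m_i-1}}\le r/8,\qquad i=1,2.
\end{equation}
We define
\begin{equation}\label{defbar}
\bar\rho_i[z](x)=\frac1N\sum_{\alpha=1}^N\varphi_i\big(x-a_{i,\alpha}-(\xi_\alpha\cdot z)\ee\big).
\end{equation}
The positions of the bumps are integrals of $\bar\rho_i[z]$ against fixed smooth functions, and they determine $z$ linearly. Hence \eqref{defbar} is an embedding.

We now define the reciprocal kernel. Let $P$ be the orthogonal projector of $\R^N$ onto the vectors of the form $(\lambda+\xi_\alpha\cdot z)_\alpha$, with $\lambda\in\R$ and $z\in\R^n$. Consider the $d\times d$ matrices $A_{\alpha\beta}=\mathrm{diag}(P_{\alpha\beta},1/N,\dots,1/N)$. Then $A_{\alpha\beta}=A_{\beta\alpha}$ and $\sum_\beta A_{\alpha\beta}=I$. Moreover $(\PP c)_\alpha=\sum_\beta A_{\alpha\beta}c_\beta$ defines the orthogonal projector of $(\R^d)^N$ onto
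\[
L=\big\{\big(x+(\xi_\alpha\cdot z)\ee\big)_\alpha\ :\ x\in\R^d,\ z\in\R^n\big\},
\]
and $(x,z)$ are linear coordinates on $L$. We choose an admissible $W$ such that
\[
W(a_{1,\alpha}-a_{2,\beta}+y)=\frac{\kappa N}2\,y\cdot A_{\alpha\beta}\,y,\qquad|y|\le2r.
\]
Since $W$ is even and $A_{\alpha\beta}=A_{\beta\alpha}$, the same formula gives $W(a_{2,\alpha}-a_{1,\beta}+y)$.

For the nonreciprocal part, note that the map $g\mapsto\int g(\cdot-y\cdot\ee)\varphi_i(y)\dd y$ acts on polynomials as the identity plus a map which lowers the degree. It is therefore bijective, and there are polynomials $g_{i,\alpha\beta}$ such that
\begin{equation}\label{deconv}
\int_{\R^d}g_{i,\alpha\beta}'(s-y\cdot\ee)\,\varphi_{i^*}(y)\dd y=p_{\alpha\beta}(s).
\end{equation}
We choose admissible $G_1$ and $H_1$ such that, for $|y|\le2r$,
\[
G_1(a_{1,\alpha}-a_{2,\beta}+y)=Ng_{1,\alpha\beta}(y\cdot\ee),\qquad
H_1(a_{2,\alpha}-a_{1,\beta}+y)=Ng_{2,\alpha\beta}(y\cdot\ee).
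\]

Let us call a pair $\rho$ \emph{separated} if $\rho_i=\frac1N\sum_\alpha\sigma_{i,\alpha}(\cdot-a_{i,\alpha})$, where the $\sigma_{i,\alpha}$ are probability densities with compact support in $B_r$. We write $c_{i,\alpha}=\int y\,\sigma_{i,\alpha}(y)\dd y$ for their centers, and $c_i=(c_{i,\alpha})_\alpha$. For separated pairs, the system \eqref{sys} with the kernels \eqref{kernels} is equivalent to the $2N$ equations
\begin{equation}\label{pieces}
\partial_t\sigma_{i,\alpha}=\nu_i'\Delta\sigma_{i,\alpha}^{m_i}
+\dive\Big(\sigma_{i,\alpha}\big[\kappa\big(y-(\PP c_{i^*})_\alpha\big)+\eps\, w_{i,\alpha}(y\cdot\ee)\,\ee\big]\Big),
\end{equation}
where
\[
w_{i,\alpha}(s)=\sum_{\beta=1}^N\int_{\R^d}g_{i,\alpha\beta}'(s-y\cdot\ee)\,\sigma_{i^*,\beta}(y)\dd y .
\]
By \eqref{deconv} and \eqref{ridge}, for all $x\in\R^d$ and $z\in\R^n$,
\begin{equation}\label{key}
\sigma_{i^*,\beta}=\varphi_{i^*}\big(\cdot-x-(\xi_\beta\cdot z)\ee\big)\ \ \forall\beta
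\quad\Longrightarrow\quad w_{i,\alpha}\equiv-\xi_\alpha\cdot f(z).
\end{equation}

We can now prove (i). Let $\dot z=\eps f(z)$ with $z(t)\in\Omega$. The pair $\bar\rho[z(t)]$ is separated, with centers $c_{i,\alpha}=(\xi_\alpha\cdot z)\ee$, and $\PP c_{i^*}=c_i$. By \eqref{key}, the bracket in \eqref{pieces} equals $\kappa(y-c_{i,\alpha})-\dot c_{i,\alpha}$. The first term balances the diffusion by \eqref{baren}, and the second one translates the profile. Hence \eqref{pieces} holds.

\subsection{Stability estimates}

Let $\rho$ be as in (ii). If $\eta_0$ is small, the bound on $W_\infty$ implies that $\rho(0)$ is separated and that
\begin{equation}\label{init}
W_\infty\big(\sigma_{i,\alpha}(0),\varphi_i(\cdot-(\xi_\alpha\cdot z_0)\ee)\big)\le\eta .
\end{equation}
Let $[0,T^*)$ be the maximal interval on which $\rho(t)$ is separated. By finite speed of propagation, $T^*>0$. We work on this interval. The constants $C$ depend only on the objects constructed above, and not on $\eps\le1$, $\eta$ or $T^*$.

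Define $\bar c(t)\in L$ and its coordinates $(x(t),z(t))$ by
\[
\bar c=\tfrac12\PP(c_1+c_2)=\big(x+(\xi_\alpha\cdot z)\ee\big)_\alpha .
\]
Since $|c_{i,\alpha}|\le r$, both $x(t)$ and $z(t)$ remain in fixed bounded sets. Let $q=(c_1-\bar c,c_2-\bar c)$, and let $\hat\sigma_{i,\alpha}=\sigma_{i,\alpha}(\cdot+c_{i,\alpha})$ be the centered bumps. We measure the distance to the family of exact solutions by
\[
\D^2:=\sum_{i,\alpha}W_2^2\big(\sigma_{i,\alpha},\varphi_i(\cdot-\bar c_\alpha)\big)
=|q|^2+\sum_{i,\alpha}W_2^2(\hat\sigma_{i,\alpha},\varphi_i).
\]
The equality holds because $\varphi_i$ is centered. By \eqref{init},
\begin{equation}\label{init2}
\D(0)+|x(0)|+|z(0)-z_0|\le C\eta .
\end{equation}
Polynomials are Lipschitz on bounded sets and $W_1\le W_2$. Hence \eqref{key} gives
\begin{equation}\label{werr}
|w_{i,\alpha}(s)+\xi_\alpha\cdot f(z)|+|w_{i,\alpha}'(s)|\le C\D\qquad\mbox{for }|s|\le2r.
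\end{equation}

We first estimate the centers. Let $\bar w_{i,\alpha}=\int w_{i,\alpha}(y\cdot\ee)\sigma_{i,\alpha}(y)\dd y$. Testing \eqref{pieces} with $y$ gives
\begin{equation}\label{centers}
\dot c_{i,\alpha}=-\kappa\big(c_{i,\alpha}-(\PP c_{i^*})_\alpha\big)-\eps\,\bar w_{i,\alpha}\,\ee .
\end{equation}
By \eqref{werr}, the vector $c=(c_1,c_2)$ therefore satisfies
\[
|\dot c+\kappa\mathbf Qc-\eps(v,v)|\le C\eps\D,\qquad
\mathbf Q=\begin{pmatrix}I&-\PP\\-\PP&I\end{pmatrix},\qquad v=\big((\xi_\alpha\cdot f(z))\ee\big)_\alpha\in L .
\]
The symmetric matrix $\mathbf Q$ has kernel $\{(u,u):u\in L\}$, and its nonzero eigenvalues belong to $\{1,2\}$. The orthogonal projection of $c$ onto this kernel is $(\bar c,\bar c)$, and the remaining part is $q$. Projecting the last inequality, we obtain
\begin{equation}\label{slow}
|\dot z-\eps f(z)|+|\dot x|\le C\eps\D,
\end{equation}
and
\begin{equation}\label{qest}
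\frac12\frac d{dt}|q|^2\le-\kappa|q|^2+C\eps\D^2 .
\end{equation}

We next estimate the shapes. By \eqref{pieces} and \eqref{centers}, each $\hat\sigma=\hat\sigma_{i,\alpha}$ solves
\begin{equation}\label{shape}
\partial_t\hat\sigma=\nu_i'\Delta\hat\sigma^{m_i}+\dive\big(\hat\sigma(\kappa y+b)\big),\qquad
b=\eps\big(w_{i,\alpha}((y+c_{i,\alpha})\cdot\ee)-\bar w_{i,\alpha}\big)\ee .
\end{equation}
By \eqref{werr},
\begin{equation}\label{best}
|b|+|\dive\, b|\le C\eps\D\qquad\mbox{on }B_r\mbox{ and on the support of }\hat\sigma .
\end{equation}
Let $p=\frac{m_i\nu_i'}{m_i-1}\hat\sigma^{m_i-1}$ be the pressure, and let $T$ be the optimal map from $\hat\sigma$ to $\varphi_i$. By \cite[Theorem 8.4.7]{ags}, for a.e.\ $t$,
\[
\frac12\frac d{dt}W_2^2(\hat\sigma,\varphi_i)=-\int_{\R^d}(\nabla p+\kappa y+b)\cdot(y-T(y))\,\hat\sigma\dd y .
\]
The functional $\sigma\mapsto\int\big(\frac{\nu_i'}{m_i-1}\sigma^{m_i}+\frac\kappa2|y|^2\sigma\big)$ is $\kappa$-displacement convex and $\varphi_i$ is its minimizer. The monotonicity of its subdifferential \cite[Chapter 10]{ags}, which is also the basis of the uniqueness proof in \cite{cl}, gives
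\[
\int_{\R^d}(\nabla p+\kappa y)\cdot(y-T(y))\,\hat\sigma\dd y\ge\kappa W_2^2(\hat\sigma,\varphi_i).
\]
Together with \eqref{best}, this yields $\frac12\frac d{dt}W_2^2(\hat\sigma,\varphi_i)\le-\kappa W_2^2(\hat\sigma,\varphi_i)+C\eps\D^2$. Summing over $(i,\alpha)$ and adding \eqref{qest}, we get $\frac12\frac d{dt}\D^2\le-(\kappa-C\eps)\D^2$. If $\eps_0$ is small enough, we conclude that
\begin{equation}\label{decay}
\D(t)\le C\eta\,e^{-\kappa t/2},\qquad 0\le t<T^* .
\end{equation}

\subsection{Control of the supports and passage to the limit}

We begin with the radii of the bumps. The pressure in \eqref{shape} satisfies $\mathcal Lp=0$ in its positivity set, where
\[
\mathcal Lp:=\partial_tp-(m_i-1)\,p\,(\Delta p+\kappa d+\dive\, b)-\nabla p\cdot(\nabla p+\kappa y+b).
\]
Let $\bar p=\frac\kappa2(R(t)^2-|y|^2)_+$, with $R(t)\le r$. Where $\bar p>0$, \eqref{best} gives
\[
\mathcal L\bar p=\kappa R\dot R-(m_i-1)\,\bar p\,\dive\, b+\kappa\, y\cdot b\ge\kappa R\,(\dot R-C_1\eps\D)
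\]
for some constant $C_1$. We choose $\dot R=C_1\eps\D$ and $R(0)=R_i^0$. By \eqref{radius} and \eqref{decay}, $R(t)\le r/8+C\eta\le r/4$ if $\eta_0$ is small. The $m_i$-th power of the density with pressure $\bar p$ is $C^1$, so this density is a weak supersolution of \eqref{shape}.

At $t=0$ we have $p\le2^{m_i-1}\frac\kappa2R_i^2$. By \eqref{init}, $p$ is supported in the closed ball of radius $R_i+2\eta\le2R_i$. The definition of $R_i^0$ thus ensures that $p\le\bar p$ at $t=0$. By comparison,
\begin{equation}\label{supp}
\mathrm{supp}\,\hat\sigma_{i,\alpha}(t)\subset\overline{B_{r/4}},\qquad 0\le t<T^* .
\end{equation}

We turn to the positions. Let $\Lambda$ be the Lipschitz constant of $f$ on a fixed ball which contains the $1$-neighborhood of all possible values of $z(t)$. We assume that $\eps_0\Lambda\le\kappa/4$. For $\tau<T^*$, let $z_\tau$ be the solution of $\dot z_\tau=\eps f(z_\tau)$ with $z_\tau(\tau)=z(\tau)$. By \eqref{slow}, \eqref{decay} and Gronwall's lemma, applied backward in time,
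\begin{equation}\label{phase}
|z_\tau(t)-z(t)|\le C\eps\eta\int_t^\tau e^{\eps\Lambda(s-t)}e^{-\kappa s/2}\dd s\le C\eta\,e^{-\kappa t/2},\qquad0\le t\le\tau .
\end{equation}
For $\eta_0$ small this bound is less than $1$, so $z_\tau$ does remain in the ball above on $[0,\tau]$. By \eqref{init2}, $z_\tau(0)$ lies in the closed ball of radius $C\eta$ about $z_0$, which is contained in $\Omega$ if $\eta_0$ is small. Since $\Omega$ is forward invariant, $z(\tau)=z_\tau(\tau)\in\Omega$.

Moreover $|x(\tau)|\le C\eta$, by \eqref{init2}, \eqref{slow} and \eqref{decay}. Therefore
\[
|c_{i,\alpha}(\tau)|\le|x(\tau)|+r/8+\D(\tau)\le r/4 .
\]
Together with \eqref{supp}, this shows that every $\sigma_{i,\alpha}$ is supported in $\overline{B_{r/2}}$ on $[0,T^*)$. If $T^*$ were finite, finite speed of propagation would keep $\rho$ separated beyond $T^*$. Hence $T^*=\infty$.

Finally, let $\tau\to\infty$ along a sequence for which $z_\tau(0)$ converges. The limit belongs to $\Omega$ and generates a solution $z_\infty$ which satisfies $|z_\infty(t)-z(t)|\le C\eta e^{-\kappa t/2}$, by \eqref{phase}. By \eqref{slow} and \eqref{decay}, $x(t)$ converges to some $x_\infty$ at the same rate. Combining these two facts with \eqref{decay} and the convexity of $W_2^2$ gives \eqref{attr}. Theorem \ref{thm-pme} is proved.

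\section{The linear diffusion case}\label{sec-lin}

We now take $m_1=m_2=1$. Solutions are then positive, so bumps cannot be kept apart. We work instead near the uniform state, and store the variable $z$ in the amplitudes of some Fourier modes. We fix an integer $s>d/2+1$, and measure the distance between solutions in $H^s(\T^d)$. Admissible kernels carry the $C^\infty$ topology.

\begin{thm}\label{thm-lin}
Let $d\ge1$ and $\eta>0$. Let $f$ be a $C^1$ vector field on $\R^n$ which points strictly inward on the boundary of a closed ball $B$. There exist an integer $N$, an admissible kernel $F_0$, and an open set $\mathcal O$ of quadruples $(F,G,H,K)$ of admissible kernels whose closure contains $(F_0,0,0,0)$, with the following property. For every quadruple in $\mathcal O$ there is a $C^1$ embedding $\Theta$ of $B\times\T^N$ into the pairs of positive probability densities in $H^s$ such that:
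\begin{itemize}
\item[(i)] The image of $\Theta$ is forward invariant under \eqref{sys}. After a linear change of time, the flow on it is given by
\[
\dot z=\tilde f(z,\theta),\quad\dot\theta=\tilde g(z,\theta),\qquad\Vert\tilde f-f\Vert_{C^1(B\times\T^N)}+\Vert\tilde g\Vert_{C^1(B\times\T^N)}\le\eta .
\]
\item[(ii)] The slice $\Theta(B\times\{0\})$ consists of even densities and is forward invariant.
\item[(iii)] Let $z_0$ be an interior point of $B$ and $\theta_0\in\T^N$. Every solution which starts close enough to $\Theta(z_0,\theta_0)$ converges exponentially fast to a solution in the image of $\Theta$ which also starts close to this point.
\end{itemize}
\end{thm}

The limiting system, with kernels $(F_0,0,0,0)$, consists of two decoupled gradient flows. Before proving the theorem we need two lemmas. The first one shows that a special family of differential equations, in the variables $(J,\theta)\in(0,\infty)^N\times\T^N$, is already universal:
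\begin{equation}\label{net}
\dot J_j=\Gamma_jJ_j\Big(\bar r_j+\sum_{l=1}^N\bar c_{jl}J_l-J_j^2\Big),\qquad\dot\theta_j=0,\qquad j=1,\dots,N.
\end{equation}
After a translation, we may assume that a ball $B'$ concentric with $B$ and strictly larger has its closure in $(0,\infty)^n$. After decreasing $\eta$, we may also assume that every vector field which is $\eta$-close to $f$ points strictly inward on $\partial B$.

\begin{lem}\label{lem-net}
There are $N\ge n$, constants $\Gamma_j>0$, $\bar r_j\in\R$, $\bar c_{jl}\in\R$, and a compact set $Q\subset(0,\infty)^N$ with the following property. Write $J=(z,y)$ with $z\in\R^n$. Every vector field which is close enough to \eqref{net} in $C^1(Q\times\T^N)$ has a forward invariant $C^1$ graph $y=h(z,\theta)$ over $B\times\T^N$, contained in the interior of $Q\times\T^N$. The vector field induced on this graph is $\eta$-close to $(f,0)$ in $C^1$. Orbits starting near an interior point of the graph converge exponentially fast to orbits in the graph which start near that point.
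\end{lem}

\begin{proof}
Consider the functions $z\mapsto\sqrt{1+\xi\cdot z}$, where $|\xi\cdot z|\le1/2$ on $B'$. The closure of their span in $C^1(\overline{B'})$ contains their derivatives of all orders with respect to $\xi$ at $\xi=0$. These derivatives are nonzero multiples of all the monomials in $z$, so the span is dense. We can therefore find finitely many vectors $\xi_l$ and coefficients $\bar c_{jl}$ such that the vector field
\[
f_j^*(z)=z_j\Big(\sum_l\bar c_{jl}\sqrt{1+\xi_l\cdot z}-z_j^2\Big),\qquad j=1,\dots,n,
\]
is $\eta/2$-close to $f$ in $C^1(\overline{B'})$. For $\Gamma>0$, the system
\begin{equation}\label{net2}
\dot z_j=z_j\Big(\sum_l\bar c_{jl}y_l-z_j^2\Big),\qquad\dot y_l=\Gamma y_l\big(1+\xi_l\cdot z-y_l^2\big),\qquad\dot\theta=0
\end{equation}
is of the form \eqref{net}. Let $Q$ be the set where $z\in\overline{B'}$ and $1/2\le y_l\le2$.

Divide the vector field \eqref{net2} by $\Gamma$. As $\Gamma\to\infty$, it converges in $C^1$ to a vector field for which $\{y_l=\sqrt{1+\xi_l\cdot z}\}$ is a manifold of equilibria, with normal eigenvalues $-2y_l^2<0$. We use the persistence theorem for compact normally attracting manifolds \cite{fen,hps}: every $C^1$-close vector field has a $C^1$-close invariant manifold, which attracts nearby orbits exponentially fast with asymptotic phase. To apply it without boundary, multiply both the perturbation and the terms $\xi_l\cdot z$ by a cutoff in $z$, equal to $1$ near $B$ and supported in $B'$, and let $z$ vary in a large torus.

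We fix $\Gamma$ large, and then take a vector field close enough to \eqref{net2}. We obtain an invariant graph $y=h(z,\theta)$ with $h_l$ as close as we wish to $\sqrt{1+\xi_l\cdot z}$ in $C^1$ over $B\times\T^N$. Substituting $y=h$ in the equations for $z$ and $\theta$ gives a vector field which is $\eta/2$-close to $(f^*,0)$. It points inward on $\partial B\times\T^N$, so the part of the graph over $B\times\T^N$ is forward invariant, and the cutoff plays no role near it.
\end{proof}

The second lemma computes the nonlinear interaction of $N$ Fourier modes. Let
\[
k_j=10^j,\qquad\chi_j(x)=e^{2\pi ik_jx_1},\qquad j=1,\dots,N,
\]
and write $\langle\rho,\chi\rangle=\int_{\T^d}\rho\,\bar\chi$. The property of these frequencies that we use is
\begin{equation}\label{nonres}
\sum_jn_jk_j\ne0\qquad\mbox{whenever }n\in\Z^N,\ 0<\sum_j|n_j|\le9 .
\end{equation}
We consider the kernels $K=0$ and
\begin{equation}\label{trig}
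\begin{split}
F&=-2\nu_1\,\re\Big(\sum_ju_j\chi_j+\sum_{j\le l}u_{jl}\chi_j\chi_l\Big),\qquad G=-2\nu_1\,\re\sum_jg_j\chi_j,\\
H&=-2\nu_2\,\re\Big(\sum_jh_j\chi_j+\sum_{j<l}h_{jl}\chi_j\chi_l\Big),
\end{split}
\end{equation}
with real coefficients. We set $u_{lj}=u_{jl}$, $h_{lj}=h_{jl}$ and $h_{jj}=0$. The kernel $F_0$ is defined by $u_j=1$, $u_{jj}=1/2$ and $u_{jl}=0$ for $j\ne l$. For general kernels we write $\lambda=(F-F_0,G,H,K)$, and regard $\lambda$ as a parameter in the Hilbert space of quadruples of even functions in $H^{s+2}$.

The system \eqref{sys} reads $\partial_t\rho_i=\nu_i\,\dive(\rho_i\nabla\mu_i)$, where
\[
\mu_1=\log\rho_1+\nu_1^{-1}(F\star\rho_1+G\star\rho_2),\qquad
\mu_2=\log\rho_2+\nu_2^{-1}(H\star\rho_1+K\star\rho_2).
\]
We subtract from each $\mu_i$ its mean, so that $\mu=\mu(\rho,\lambda)$ takes values in the space $\mathcal H$ of pairs of $H^s$ functions with zero mean. At $\rho=(1,1)$ and $\lambda=0$, the derivative of $\mu$ in $\rho$ is a Fourier multiplier. In the first component it equals $0$ on $\chi_j^{\pm1}$ and $1/2$ on $\chi_j^{\pm2}$, and it equals $1$ on all the other modes. We identify its kernel $E_0$ with $\C^N$ through $A\mapsto(2\re\sum_jA_j\chi_j,0)$, and denote by $\Pi$ the orthogonal projector onto $E_0$.

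By the implicit function theorem, for small $A\in\C^N$, $\lambda$ and $\zeta\in(I-\Pi)\mathcal H$, there is a unique $\rho$ near $(1,1)$ such that
\[
\langle\rho_1,\chi_j\rangle=A_j\quad\forall j,\qquad(I-\Pi)\mu(\rho,\lambda)=\zeta .
\]
For this $\rho$ we set $\tilde S(A,\lambda,\zeta)=\Pi\mu(\rho,\lambda)\in\C^N$, and $S(A,\lambda)=\tilde S(A,\lambda,0)$. These maps are real analytic.

\begin{lem}\label{lem-S}
For the kernels \eqref{trig},
\begin{equation}\label{Sexp}
-S_j=A_j\Big(r_j+\sum_{l=1}^Nc_{jl}|A_l|^2-\frac23|A_j|^4\Big)+O\big(|\lambda||A|^5+|A|^6\big),
\end{equation}
where $r_j=u_j-1+g_jh_j$ and
\begin{equation}\label{coef}
c_{jj}=\frac{u_{jj}}{2(1-u_{jj})}-\frac{1+g_jh_j^3}2,\qquad
c_{jl}=\frac{u_{jl}+g_jh_lh_{jl}}{1-u_{jl}}\quad(j\ne l).
\end{equation}
\end{lem}

\begin{proof}
For $\zeta=0$, each $\rho_i$ is a Gibbs density $e^\psi/\int e^\psi$, with an exponent of the form $\psi=2\re(\sum_j\psi_j\chi_j+\sum_{j\le l}\psi_{jl}\chi_j\chi_l)$. Its coefficients are
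\begin{equation}\label{psis}
\begin{aligned}
&\psi_j=S_j+u_jA_j+g_j\langle\rho_2,\chi_j\rangle,&&\psi_{jl}=u_{jl}\langle\rho_1,\chi_j\chi_l\rangle&&\mbox{for }\rho_1,\\
&\psi_j=h_jA_j,&&\psi_{jl}=h_{jl}\langle\rho_1,\chi_j\chi_l\rangle&&\mbox{for }\rho_2 .
\end{aligned}
\end{equation}
By translation invariance and \eqref{nonres}, the Taylor expansion of $S_j$ up to degree $5$ contains only monomials of the form $A_j\prod_l|A_l|^{2n_l}$. Likewise $\psi_j=O(|A|)$ and $\psi_{jl}=O(|A|^2)$. Expanding the exponential and using \eqref{nonres}, we find for both densities, with $j\ne l$ in the first line,
\begin{gather*}
\langle\rho,\chi_j^2\rangle=\psi_{jj}+\tfrac12\psi_j^2+O(|A|^4),\qquad
\langle\rho,\chi_j\chi_l\rangle=\psi_{jl}+\psi_j\psi_l+O(|A|^4),\\
\langle\rho,\chi_j\rangle=\psi_j-\tfrac12|\psi_j|^2\psi_j+\sum_{l=1}^N\psi_{jl}\bar\psi_l+O(|A|^5).
\end{gather*}
For $\rho_1$, the first line gives, up to terms $O(|A|^4)$,
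\[
\langle\rho_1,\chi_j^2\rangle=\frac{A_j^2}{2(1-u_{jj})},\qquad\langle\rho_1,\chi_j\chi_l\rangle=\frac{A_jA_l}{1-u_{jl}} .
\]
The second line, applied first to $\rho_1$ and then to $\rho_2$, gives, up to terms $O(|A|^5)$,
\begin{align*}
S_j+u_jA_j+g_j\langle\rho_2,\chi_j\rangle&=A_j\Big(1+\Big(\frac12-\frac{u_{jj}}{2(1-u_{jj})}\Big)|A_j|^2-\sum_{l\ne j}\frac{u_{jl}}{1-u_{jl}}|A_l|^2\Big),\\
\langle\rho_2,\chi_j\rangle&=A_j\Big(h_j-\frac12h_j^3|A_j|^2+\sum_{l\ne j}\frac{h_lh_{jl}}{1-u_{jl}}|A_l|^2\Big).
\end{align*}
This proves the formulas for $r_j$ and $c_{jl}$.

It remains to compute the terms of degree $5$ at $\lambda=0$. They depend only on the integrals of products of at most six factors $\chi_l^{\pm1}$. By \eqref{nonres}, these integrals are the same as if the $\chi_l$ were independent and uniformly distributed on the circle. At $\lambda=0$ the exponent in $\rho_1$ is a sum of functions of the individual $\chi_l$, so the Gibbs density would then factorize. We may therefore assume that $N=1$ and, by a translation, that $A$ is real.

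Let $\hat\rho_n=\langle\rho_1,\chi_1^n\rangle$, so that $\hat\rho_0=1$, $\hat\rho_1=A$ and $\hat\rho_{-n}=\hat\rho_n$. By \eqref{psis}, $\psi_1=A+S$ and $\psi_{11}=\hat\rho_2/2$. The identity $\nabla\rho_1=\rho_1\nabla\psi$ becomes
\[
n\hat\rho_n=(A+S)(\hat\rho_{n-1}-\hat\rho_{n+1})+\hat\rho_2(\hat\rho_{n-2}-\hat\rho_{n+2}).
\]
We have $S=O(A^3)$ and $\hat\rho_n=O(|A|^n)$. The cases $n=2$ and $n=3$ give $\hat\rho_2=A^2+O(A^4)$ and $\hat\rho_3=\frac23A^3+O(A^5)$. The case $n=1$ gives $S(1-\hat\rho_2)=\hat\rho_2\hat\rho_3$. Hence $S=\frac23A^5+O(A^7)$.
\end{proof}

Note that $c_{jl}-c_{lj}$ is proportional to $g_jh_l-g_lh_j$, which vanishes when $G$ and $H$ are proportional. This is where nonreciprocity enters.

\begin{proof}[Proof of Theorem \ref{thm-lin}]
We take $N$ and the system \eqref{net} from Lemma \ref{lem-net}, and argue in three steps.

\smallskip

{\bf Step 1:} The center manifold. For $\rho-(1,1)\in\mathcal H$, \eqref{sys} is a semilinear parabolic equation. Its nonlinearity is polynomial in $(\rho,\lambda)$ and maps $H^s$ to $H^{s-1}$. At $\lambda=0$, its linearization is a Fourier multiplier with kernel $E_0$, and the rest of the spectrum is negative and bounded away from $0$. The center manifold theorem with parameters (see \cite[Chapter 6]{henry} and \cite[Chapter 2]{hi}) provides $C^3$ maps $\Phi(A,\lambda)\in(1,1)+\mathcal H$ and $R(A,\lambda)\in\C^N$, defined near $(0,0)$, with the following properties.
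\begin{itemize}
\item $\Pi(\Phi(A,\lambda)-(1,1))=A$, $\Phi(0,0)=(1,1)$, and $D_A\Phi(0,0)$ is the inclusion of $E_0$ in $\mathcal H$.
\item If $\dot A=R(A,\lambda)$, then $\Phi(A(t),\lambda)$ solves \eqref{sys}.
\item $\Phi$ and $R$ commute with translations and with the reflection $x\mapsto-x$, which acts by $A\mapsto\bar A$.
\item A solution which starts near $\Phi(A_0,\lambda)$ converges exponentially fast to a solution $\Phi(A(t),\lambda)$ with $A(0)$ near $A_0$, provided that $A(t)$ stays in a fixed neighborhood of $0$.
\end{itemize}

\smallskip

{\bf Step 2:} The reduced vector field. The invariance of the center manifold means that $\nu_i\,\dive(\Phi_i\nabla\mu_i(\Phi,\lambda))=D_A\Phi_i\,R$ for $i=1,2$. We invert the elliptic operators $\nu_i\,\dive(\Phi_i\nabla\cdot)$ on functions with zero mean, and obtain
\[
\mu(\Phi(A,\lambda),\lambda)=\mathcal T(A,\lambda)\,R(A,\lambda).
\]
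Here $\mathcal T$ is a $C^2$ family of $\R$-linear maps from $\C^N$ to $\mathcal H$. The map $\mathcal T(0,0)$ takes values in $E_0$ and equals $-\mathrm{diag}(\gamma_j^{-1})$, where $\gamma_j=\nu_1(2\pi k_j)^2$. Set $\zeta=(I-\Pi)\mathcal TR$. By the definition of $\tilde S$,
\[
\Pi\mathcal TR=\tilde S(A,\lambda,\zeta)=S(A,\lambda)+M\zeta,\qquad M=\int_0^1D_\zeta\tilde S(A,\lambda,\tau\zeta)\dd\tau .
\]
Thus $S=(\Pi\mathcal T-M(I-\Pi)\mathcal T)R$. The matrix in parentheses is $C^2$ in $(A,\lambda)$, and equals $-\mathrm{diag}(\gamma_j^{-1})$ at the origin. Inverting it, we get
\begin{equation}\label{RS}
R=-\big(\mathrm{diag}(\gamma_j)+E(A,\lambda)\big)S,\qquad E\in C^2,\quad E(0,0)=0 .
\end{equation}

\smallskip

{\bf Step 3:} Choice of the kernels. Define $s_j>0$ by $\frac43\gamma_js_j^2=\Gamma_j$. For small $\delta>0$, we want coefficients in \eqref{trig} such that
\begin{equation}\label{target}
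r_j=\tfrac23\,\delta^4s_j^2\,\bar r_j,\qquad c_{jl}=\tfrac23\,\delta^2\,\frac{s_j^2}{s_l}\,\bar c_{jl} .
\end{equation}
We take $h_j=\delta^{1/2}$ and $g_j=j\delta^{1/2}$. The formulas for $r_j$ and $c_{jj}$ then determine $u_j=1+O(\delta)$ and $u_{jj}=\frac12+O(\delta^2)$. For $j<l$, set $U=u_{jl}/(1-u_{jl})$ and $V=h_{jl}/(1-u_{jl})$. By \eqref{coef}, we must solve
\[
U+j\delta V=c_{jl},\qquad U+l\delta V=c_{lj}.
\]
This system has a unique solution, with $U=O(\delta^2)$ and $V=O(\delta)$. We have thus defined parameters $\lambda_\delta$ which satisfy \eqref{target}. They are trigonometric polynomials of bounded degree, and they tend to $0$ with $\delta$.

We now set $A_j=\delta\sqrt{s_jJ_j}\,e^{2\pi i\theta_j}$ and use $\delta^4t$ as the time variable. By \eqref{Sexp}, \eqref{target} and the analyticity of $S$,
\[
-\delta^{-5}S_j(A,\lambda_\delta)\longrightarrow\tfrac23\,s_j^2\sqrt{s_jJ_j}\,e^{2\pi i\theta_j}\Big(\bar r_j+\sum_l\bar c_{jl}J_l-J_j^2\Big)\qquad\mbox{in }C^1(Q\times\T^N)
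\]
as $\delta\to0$. In the same variables, $E(A,\lambda_\delta)\to0$ in $C^1$. By \eqref{RS}, the equation $\dot A=R(A,\lambda_\delta)$ therefore converges to \eqref{net} in $C^1(Q\times\T^N)$. So Lemma \ref{lem-net} applies to it for all small $\delta$. Since $R$ is $C^3$ in $(A,\lambda)$, the lemma also applies for all $\lambda$ in an open neighborhood of $\lambda_\delta$. We let $\mathcal O$ be the set of admissible kernels in the union of these neighborhoods.

Let $\Theta(z,\theta)$ be the image under $\Phi(\cdot,\lambda)$ of the point with coordinates $J=(z,h(z,\theta))$ and $\theta$. Then (i) follows from Lemma \ref{lem-net}. The set $\{\theta=0\}$ corresponds to real positive $A_j$. By the reflection symmetry, it is invariant under the reduced flow and is mapped by $\Phi$ to even densities. This gives (ii). Finally, a solution which starts near $\Theta(z_0,\theta_0)$ is associated by Step 1 with an orbit $A(t)$ which starts near the graph. By Lemma \ref{lem-net}, this orbit stays in $Q\times\T^N$ and converges exponentially fast to an orbit in the graph. This gives (iii).
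\end{proof}

\section{Chaos and computation}\label{sec-cons}

We conclude with some consequences for the long-time behavior of \eqref{sys}. They hold in every dimension $d\ge1$ and for all $\nu_1,\nu_2>0$. We start with porous medium diffusion, where exactness allows us to import results about specific equations.

\begin{cor}\label{cor-pme}
Let $m_1,m_2>1$. Each of the following occurs for some admissible kernels with $F=K=0$ and $G-H$ arbitrarily small in $C^\infty$.
\begin{itemize}
\item[(a)] The system \eqref{sys} contains an exact copy of the Lorenz attractor. Every solution which starts near it, in the sense of Theorem \ref{thm-pme}(ii), converges exponentially fast to a translate of an embedded orbit of the Lorenz equations.
\item[(b)] The system \eqref{sys} is Turing complete in the sense of \cite{cmp}. That is, to every Turing machine, input and finite output string correspond an initial datum and an open set of densities, such that the solution enters the open set if and only if the machine halts with that output.
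\end{itemize}
\end{cor}

\begin{proof}
For (a), apply Theorem \ref{thm-pme} to
\[
f(z)=\big(10(z_2-z_1),\ 28z_1-z_2-z_1z_3,\ z_1z_2-\tfrac83z_3\big),
\]
with $\Omega$ a large ball centered at $(0,0,38)$, which is forward invariant. Tucker \cite{tucker} proved that this vector field has a strange attractor. Here each species consists of $27$ bumps.

For (b), Cardona, Miranda and Peralta-Salas \cite{cmp} constructed a Turing complete polynomial vector field on a sphere. We apply Theorem \ref{thm-pme}(i) to it, with $\Omega$ a ball containing the sphere. The initial data are given by the explicit formula \eqref{defbar}. As noted after that formula, $z$ is the restriction of a continuous affine function of $\rho$, so open sets of values of $z$ correspond to open sets of densities.
\end{proof}

With linear diffusion, the complex behavior is robust under changes of the kernels.

\begin{cor}\label{cor-lin}
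Let $m_1=m_2=1$. Each of the following occurs for an open set of admissible kernels whose closure contains a system with $G=H=0$.
\begin{itemize}
\item[(a)] Given a compact hyperbolic set of a smooth flow in $\R^n$, the system \eqref{sys} has a compact invariant set which is orbit equivalent to it. In particular, \eqref{sys} can have positive topological entropy.
\item[(b)] There is a nonempty open set of initial data whose solutions do not converge to a steady state, even modulo translations.
\end{itemize}
\end{cor}

\begin{proof}
For (a), modify the vector field away from the hyperbolic set so that it points inward on the boundary of a large ball. By Theorem \ref{thm-lin}(i) and (ii), the flow on the even slice is generated by $\tilde f(\cdot,0)$, which is arbitrarily $C^1$-close to $f$. The claim follows from the structural stability of hyperbolic sets \cite[Section 18.2]{kh}. For positive entropy, take the suspension of a horseshoe.

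For (b), take $f$ with an attracting periodic orbit. Let $Z$ be a compact neighborhood of this orbit on which $f$ does not vanish, and on whose boundary $f$ points strictly inward. If $\eta$ is small, $Z\times\T^N$ is forward invariant and $|\tilde f-f|\le\frac12|f|$ on it. Hence $z(t)$ has no limit along any orbit in $Z\times\T^N$. By Theorem \ref{thm-lin}(iii), the same is true of the quantities $z_j=|\langle\rho_1,\chi_j\rangle|^2/(\delta^2s_j)$, $j\le n$, for an open set of initial data. These quantities are invariant under translations.
\end{proof}

\begin{rem}
The proof of Theorem \ref{thm-pme} is local in space, and works without change on $\R^d$ with compactly supported kernels. It also covers a single species with a kernel that is not even. Indeed, if $m_1=m_2$ and $\nu_1=\nu_2$, then for separated pairs the sum $\rho_1+\rho_2$ solves a scalar equation. Its kernel equals $G$ near the points $a_{1,\alpha}-a_{2,\beta}$, equals $H$ near the points $a_{2,\alpha}-a_{1,\beta}$, and vanishes near the points $a_{i,\alpha}-a_{i,\beta}$.
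\end{rem}

\begin{rem}
Our results have limits. The kernels are designed for the given vector field, the attraction is local, and the mixed case $m_1=1<m_2$ is not treated. The kernels combine attraction and repulsion, and they are not radial when $d\ge2$. For $d=1$, parts (i) and (ii) of Theorem \ref{thm-lin} can also be achieved with purely attractive kernels. The densities $\Theta(z,\theta)$ have period $1/2$, so adding $-\Lambda\cos2\pi x$ to all four kernels does not affect them, and for large $\Lambda$ it makes the kernels strictly increasing on $(0,1/2)$. However, part (iii) is then lost. We do not know whether purely attractive kernels can produce a chaotic \emph{attractor}.
\end{rem}

\end{document}
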